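# ROOT-$n$ LEARNING OF OPTIMAL MENUS FOR SEVERAL INDEPENDENT GOODS

Claude

*Autonomous unpublished manuscript*

A seller observes $n$ samples of a buyer's independent values for $m$ goods and may offer any menu of priced lotteries. It is shown that a slight discount of the menu that is optimal for the product of the empirical marginals loses $O(\sqrt{m/n})$ revenue against a unit-demand buyer, and that no procedure does better. The sample complexity is therefore of exact order $m\varepsilon^{-2}$, whereas the previous upper bound was $m\varepsilon^{-4}$. The optimal exponent $2$ is also obtained for additive buyers. The proof treats the revenue as a local $U$-statistic whose bandwidth is the discount.

**1. Introduction.** Let $X_1,\dots,X_n$ be independent copies of a random vector $X=(X^1,\dots,X^m)$ with law $F=F_1\times\cdots\times F_m$ on $[0,1]^m$. The coordinates of $X$ are the values that a buyer attaches to $m$ goods.

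A *menu* is a compact set $M\subset[0,1]^m\times[0,\infty)$ containing $(0,0)$. Its option $(q,p)$ delivers good $i$ with probability $q_i$ and costs $p$. A buyer with values $v$ chooses an option maximizing $\langle q,v\rangle-p$, with ties resolved in favor of the highest price, and pays $p_M(v)$. The revenue of $M$ under a law $G$ is

$$R(M,G)=\int p_M\,dG. \tag{1.1}$$

The buyer is *additive* if all $q\in[0,1]^m$ are allowed, and *unit-demand* if $\sum_iq_i\le1$ is required. Menus describe all truthful selling mechanisms for such buyers. The problem is to determine how many samples are needed to find a menu whose revenue is within $\varepsilon$ of the best possible.

For one good the answer is of order $\varepsilon^{-2}$ (see Huang, Mansour and Roughgarden [12]). Guo, Huang and Zhang [9] settled the single-parameter case with many buyers, up to logarithms. Their argument uses monotonicity of the revenue in the distribution, which fails for two goods (Hart and Reny [11]). If the values may be dependent, exponentially many samples in $m$ are necessary (Dughmi, Han and Nisan [4]).

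For independent values, Gonczarowski and Weinberg [7] proved that polynomially many samples suffice. Guo, Huang, Tang and Zhang [8] sharpened the bound to order $m\varepsilon^{-4}$ for a unit-demand buyer. The fourth power arises because values are rounded to a grid of mesh $\varepsilon^2$, each of whose points is then learned separately. The square-root continuity of the revenue in the Wasserstein distance (Hart and Nisan [10]) leads to the same exponent. Nearly sharp bounds are known for the much smaller class of deterministic item prices (Teng and Wang [14]). For general menus, as far as we know, the gap between $\varepsilon^{-2}$ and $\varepsilon^{-4}$ has remained open even for two goods. The same gap was recently closed in a different model, vertex sampling for dense constraint satisfaction (Bender and Krauthgamer [3], Bei and Wu [2]); we do not use those results.

Our purpose is to close it for menus. The difficulty is that payments can be very irregular. Take $m=2$, a finite set of numbers $x\in[0,1]$ and arbitrary $y_x\in\{0,1/2\}$, and offer the options

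$$q=(x/2,\ y_x),\qquad p=x^2/4+y_x. \tag{1.2}$$

The buyer with values $(x,1)$ pays $x^2/4+y_x$. Thus payments shatter arbitrarily large sets, even on a single line.

Our starting point is an idea of Frees [5], developed for processes by Giné and Mason [6]. A $U$-statistic whose kernel is smoothed at a vanishing bandwidth can still converge at the rate $n^{-1/2}$. This is because it is governed by its first Hoeffding projection, in which all variables but one have been integrated out. Let $\widehat F_i$ be the empirical law of $X_1^i,\dots,X_n^i$ and put $\widehat F=\widehat F_1\times\cdots\times\widehat F_m$. Then

$$\int\varphi\,d\widehat F=n^{-m}\sum_{l_1,\dots,l_m}\varphi(X^1_{l_1},\dots,X^m_{l_m}) \tag{1.3}$$

is an $m$-sample $U$-statistic, and we apply it to a smoothed payment function. The argument has three steps.

1. Discounting the prices by a fraction $\eta$ smooths the payment at bandwidth $\eta$. The first projections of the smoothed payment are differences of convex functions of one variable.
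2. These projections have size $1/\eta$, and by (1.2) they do not form a Donsker class as $\eta\to0$, so the results of [6] do not apply. However, for a *nearly optimal* menu, halving the bandwidth changes the smoothed payment only slightly in $L_2$. A variance-sensitive inequality makes these changes summable.
3. Instead of estimating the degenerate terms as in [6], we integrate the linear term along a path of product measures from $\widehat F$ to $F$. This keeps the dependence on $m$ sharp.

The use of a discount to make a menu robust is well known; it is credited to Nisan in Balcan, Blum, Hartline and Mansour [1]. Maximizing revenue under a product of empirical marginals is the approach of [7, 8]. Localization by excess risk is standard in learning theory (Koltchinskii [13]). The new observation is that near-optimality controls all discounts simultaneously.

Section 2 contains the statements and examples, and Section 3 the proofs.

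**2. Main results and examples.** We write $G\varphi=\int\varphi\,dG$, and $C,c$ denote positive absolute constants. For $0<\lambda\le1$ let $\lambda M=\{(q,\lambda p):(q,p)\in M\}$.

DEFINITION 1. Let $H\ge1$. A nonempty family $\mathcal M$ of menus is *$H$-admissible* if $\sum_iq_i\le H$ for all its options, and $\lambda M\in\mathcal M$ whenever $M\in\mathcal M$ and $0<\lambda\le1$. We set

$$\operatorname{Rev}(G)=\sup_{M\in\mathcal M}R(M,G),$$

and call $\operatorname{Rev}(F)-R(M,F)$ the *regret* of $M$.

2.1. *Upper and lower bounds.* Nothing is assumed about the marginals $F_i$ on $[0,1]$. In particular, they may have atoms.

THEOREM 1. *There is a random variable $Z\ge0$ with $EZ^4\le C$ such that the following hold for every $H$-admissible family $\mathcal M$.*

(a) $|\operatorname{Rev}(\widehat F)-\operatorname{Rev}(F)|\le4HZ\sqrt{m/n}$.

(b) *Simultaneously for all $M\in\mathcal M$ and all $\eta\in\{2^{-1},2^{-2},\dots\}$,*

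$$\operatorname{Rev}(F)-R((1-\eta)M,F)\le2\big[\operatorname{Rev}(\widehat F)-R(M,\widehat F)\big]+H\Big(7\eta+\frac{32Z^2m}{n\eta}\Big). \tag{2.1}$$

COROLLARY 1. *Let $n\ge m$, and let $\eta$ be the largest of the numbers $2^{-1},2^{-2},\dots$ not exceeding $\sqrt{m/n}$. If $\widehat M\in\mathcal M$ is measurably chosen with $R(\widehat M,\widehat F)\ge\operatorname{Rev}(\widehat F)-H\eta$, then*

$$E\big[\operatorname{Rev}(F)-R((1-\eta)\widehat M,F)\big]\le CH\sqrt{m/n}.$$

This follows by taking expectations in (2.1), since $\eta\ge\frac12\sqrt{m/n}$. The next theorem shows that the bound is sharp in both parameters.

THEOREM 2. *Let $\mathcal M$ consist of all unit-demand menus, and let $n\ge m$. For every procedure, randomized or not, that selects a menu in $\mathcal M$ from $n$ observations, there is a product law $F$ on $\{0,1/2,1\}^m$ under which*

$$\Pr\{\text{regret}\ge c\sqrt{m/n}\}\ge1/12.$$

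*For the family of all additive menus the same holds with $c/\sqrt n$ in place of $c\sqrt{m/n}$.*

REMARK 1. The learned menu is exactly truthful, and its guarantee does not depend on how the buyer breaks ties; see the proof of Lemma 1. To obtain confidence $1-\delta$, run the procedure on $O(\log(1/\delta))$ independent samples and compare the resulting menus on fresh data. By Markov's and Hoeffding's inequalities, $O(mH^2\varepsilon^{-2}\log(1/\delta))$ observations suffice in all.

REMARK 2. Our results concern one buyer and are statistical. Computing $\widehat M$ over all lotteries is a linear program with up to $n^m$ buyer types. We do not treat auctions with several buyers.

2.2. *Examples.* By the *sample complexity* we mean the least $n$ for which some procedure has regret at most $\varepsilon$ with probability $0.95$ under every product law on $[0,1]^m$. We assume $\varepsilon$ is smaller than an absolute constant.

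EXAMPLE 1 (*Unit-demand buyer*). Here $H=1$. Corollary 1 and Theorem 2 show that the sample complexity lies between $c\,m\varepsilon^{-2}$ and $C\,m\varepsilon^{-2}$. There are no logarithmic factors.

EXAMPLE 2 (*Additive buyer*). Here $H=m$, and the sample complexity is at most $Cm^3\varepsilon^{-2}$, whereas the grid argument gives order $m^5\varepsilon^{-4}$. For each fixed $m$ the order $\varepsilon^{-2}$ is exact. We do not determine the best power of $m$ in this case.

EXAMPLE 3 (*Constrained buyers and restricted menus*). Suppose a bundle is worth the largest total value of a feasible subset of it, and feasible subsets have at most $H$ elements. A lottery over bundles is then worth $\max_{q\in Q}\langle q,v\rangle$ for a finite set $Q$ of vectors with $\sum_iq_i\le H$. It can be replaced by the options $(q,p)$, $q\in Q$, so the bound $CmH^2\varepsilon^{-2}$ applies. It also applies to the best deterministic menu and to the best menu with a prescribed number of options, since discounts preserve these restrictions.

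**3. Proofs.** Dividing all $q$ and $p$ by $H$, we may assume in Sections 3.1–3.4 that $H=1$. Then all payments, and $\operatorname{Rev}(G)$, lie in $[0,1]$.

3.1. *The discount as a bandwidth.* For $M\in\mathcal M$, $1/2\le\lambda\le1$ and $0<\eta\le1/2$, define

$$u_\lambda(v)=\max_{(q,p)\in M}\big(\langle q,v\rangle-\lambda p\big),\qquad a_\eta=a_\eta^M=\frac{u_{1-\eta}-u_1}{\eta}. \tag{3.1}$$

The function $a_\eta$ is our smoothed payment. For a law $G$ on $[0,1]^m$ and a given $\eta$, put

$$V(G)=\sup_{M\in\mathcal M}Ga_\eta^M,\qquad r(M,G)=V(G)-Ga^M_\eta\ge0.$$

LEMMA 1. (a) *The function $a_\eta$ is nondecreasing in $\eta$, and*

$$p_M\le a_\eta\le\frac{p_{(1-\eta)M}}{1-\eta}\le2. \tag{3.2}$$

*Consequently,*

$$R(M,G)\le Ga_\eta\le\operatorname{Rev}(G)+2\eta,\qquad\operatorname{Rev}(G)\le V(G)\le\operatorname{Rev}(G)+2\eta. \tag{3.3}$$

(b) *If $\eta=2^{-J}$, then $a_\eta=\sum_{j=1}^Jb_j$, where $b_j$ is a linear combination of functions $u_\lambda$ whose coefficients have absolute sum $2^{j+1}$. For every $G$,*

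$$Gb_j^2\le8\cdot2^{-j}\big(1+r(M,G)/\eta\big). \tag{3.4}$$

PROOF. Monotonicity follows from the convexity of $u_\lambda(v)$ in $\lambda$. If $(q,p)$ is any maximizer for $u_1(v)$, then $u_{1-\eta}(v)\ge u_1(v)+\eta p$. If $(q',p')$ is any maximizer for $u_{1-\eta}(v)$, then $u_1(v)\ge u_{1-\eta}(v)-\eta p'$. Hence $p\le a_\eta(v)\le p'$, which gives (3.2). Since $(1-\eta)M\in\mathcal M$, we get $Ga_\eta\le\operatorname{Rev}(G)/(1-\eta)\le\operatorname{Rev}(G)+2\eta$, and (3.3) follows.

For (b), let $b_1=a_{1/2}=2u_{1/2}-2u_1$ and, for $j\ge2$,

$$b_j=a_{2^{-j}}-a_{2^{1-j}}=2^ju_{1-2^{-j}}-2^{j-1}u_{1-2^{1-j}}-2^{j-1}u_1.$$

We have $|b_j|\le2$, which proves (3.4) for $j=1$. For $2\le j\le J$, monotonicity and (3.3) give

$$G|b_j|\le Ga_{2^{1-j}}-Ga_\eta\le\operatorname{Rev}(G)+2^{2-j}-V(G)+r(M,G)\le2^{2-j}+r(M,G).$$

Now use $b_j^2\le2|b_j|$ and $\eta\le2^{-j}$. □

3.2. *An inequality for the empirical process on the line.* We consider functions on $[0,1]$ of the form

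$$s(x)=s(0)+\int_{[0,1)}(x-y)_+\,\kappa(dy), \tag{3.5}$$

where $\kappa$ is a finite signed measure. To a probability measure $\mu$ on $[0,1]$ we attach the nonincreasing weight

$$w_\mu(y)=\big(1+m\,\mu((y,1])\big)^{3/4}.$$

This weight is responsible for the sharp dependence on $m$.

LEMMA 2. *Let $P_n$ be the empirical measure of i.i.d. variables $Y_1,\dots,Y_n$ with law $P$ on $[0,1]$, and let $\nu=(P+P_n)/2$. For each integer $k\ge1$ there is a random variable $Z_k$ with $\|Z_k\|_4\le13$ such that, for all $s$ as in (3.5),*

$$\sqrt n\,|(P_n-P)s|\le Z_k\Big(\sqrt k\,\|s\|_{L_2(\nu)}+m^{-1/2}k^{-5/4}\int w_\nu\,d|\kappa|\Big). \tag{3.6}$$

PROOF. Let $Y_1',\dots,Y_n'$ be an independent sample from $P$, with empirical measure $P_n'$, and put $\mu=(P_n+P'_n)/2$. Fix both samples. With independent random signs $\epsilon_l$, define

$$\xi(f)=n^{-1/2}\sum_l\epsilon_l\big(f(Y_l)-f(Y_l')\big).$$

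This is a linear functional on $L_2(\mu)$, and $E_\epsilon\xi(f)^2\le4\mu f^2$. Khinchin's inequality gives

$$\|\xi(f)\|_4\le3\|f\|_{L_2(\mu)}, \tag{3.7}$$

the norm on the left being taken over the signs.

The function $\psi(z)=(1+m\mu((z,1]))^{-1/2}$ is nondecreasing and right continuous, with values in $(0,1]$. The level sets of $(\lfloor kz\rfloor,\lfloor k\psi(z)\rfloor)$ therefore divide $[0,1)$ into at most $2k$ cells $[a,b)$, each of length at most $1/k$. For $z$ in such a cell,

$$\frac1k\ge\psi(b-)-\psi(z)\ge\frac{m\,\mu((z,b))}{2\,w_\mu(z)^2}, \tag{3.8}$$

because $B^{-1/2}-A^{-1/2}\ge(A-B)/(2A^{3/2})$ for $A\ge B>0$.

Let $\Pi$ be the orthogonal projection in $L_2(\mu)$ onto the span of the constants and the functions $1\{x\ge b\}$ and $x1\{x\ge b\}$, where $b$ runs over the right endpoints of the cells. This span has dimension at most $5k$. Let $\chi^2$ be the sum of $\xi(e)^2$ over an orthonormal basis of it. By the Cauchy–Schwarz inequality and (3.7),

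$$|\xi(\Pi s)|\le\chi\|s\|_{L_2(\mu)},\qquad\|\chi\|_4\le\sqrt{45k}. \tag{3.9}$$

For $y$ in the cell $D=[a,b)$ we have

$$(x-y)_+=(x-y)1\{x\ge b\}+\int_y^b1_{(z,b)}(x)\,dz.$$

The first term is annihilated by $I-\Pi$. Since $w_\mu$ is nonincreasing, it follows that

$$\big|\xi\big((I-\Pi)(\cdot-y)_+\big)\big|\le w_\mu(y)\,T_D,\qquad T_D=\int_a^b\frac{|\xi((I-\Pi)1_{(z,b)})|}{w_\mu(z)}\,dz.$$

The operator $I-\Pi$ is a contraction, so (3.7) and (3.8) give $\|T_D\|_4\le3\sqrt2\,m^{-1/2}k^{-3/2}$. Summing fourth powers over the cells,

$$\Big\|\max_DT_D\Big\|_4\le6\,m^{-1/2}k^{-5/4}.$$

Put $\zeta=k^{-1/2}\chi+m^{1/2}k^{5/4}\max_DT_D$. Then $\|\zeta\|_4\le13$. Integrating in $\kappa$ and adding (3.9), we obtain for all $s$

$$|\xi(s)|\le\zeta\Big(\sqrt k\,\|s\|_{L_2(\mu)}+m^{-1/2}k^{-5/4}\int w_\mu\,d|\kappa|\Big). \tag{3.10}$$

Let $\zeta_0$ be the value of $\zeta$ when all signs equal $1$. Exchanging $Y_l$ and $Y_l'$ changes neither $\mu$ nor the joint law of the samples, and it has the same effect on $\xi$ as changing the sign $\epsilon_l$. Hence $E\zeta_0^4\le13^4$.

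Let $E'$ denote integration over the second sample, and set $Z_k=(E'\zeta_0^4)^{1/4}$. We have $(P_n-P)s=E'(P_n-P_n')s$ and $E'\mu=\nu$. Apply $E'$ to (3.10), with all signs equal to $1$, and use Hölder's inequality with exponents $4$ and $4/3$. Jensen's inequality gives

$$\big(E'\|s\|_{L_2(\mu)}^{4/3}\big)^{3/4}\le\|s\|_{L_2(\nu)}.$$

Since $w_\mu^{4/3}$ is affine in $\mu$, Minkowski's inequality gives

$$\Big(E'\Big(\int w_\mu\,d|\kappa|\Big)^{4/3}\Big)^{3/4}\le\int w_\nu\,d|\kappa|.$$

This proves (3.6). □

3.3. *The linear term.* Let $G=G_1\times\cdots\times G_m$. For bounded measurable $\varphi$, let $\pi_i\varphi(x)$ be the conditional expectation of $\varphi$ under $G$ given $v_i=x$, defined for every $x$ by integrating out the other coordinates. The functions $\pi_i\varphi-G\varphi$ are the first Hoeffding projections of $\varphi$. They are orthogonal in $L_2(G)$, so

$$\sum_{i=1}^m\|\pi_i\varphi-G\varphi\|^2_{L_2(G_i)}\le G\varphi^2. \tag{3.12}$$

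LEMMA 3. *Let $u=u_\lambda$ be as in (3.1). Then each $\pi_iu$ has the form (3.5) with a nonnegative measure $\kappa_i$, and*

$$\sum_{i=1}^m\Big(\int w_{G_i}\,d\kappa_i\Big)^{4/3}\le2m. \tag{3.13}$$

PROOF. Formula (3.1) defines a convex function $u$ on all of $\mathbf R^m$. Let $D_i(v)$ be its left partial derivative in $v_i$. If $(q,p)$ is a maximizer at $v$, then $0\le D_i(v)\le q_i$. Thus $\sum_iD_i\le1$.

It follows that $\pi_iu$ is convex with slopes in $[0,1]$. So it has the form (3.5) with $\kappa_i\ge0$ of mass at most $1$, and $\kappa_i([0,x))\le\pi_iD_i(x)$ for $x\in[0,1]$. By Fubini's theorem,

$$\int G_i((y,1])\,\kappa_i(dy)=\int\kappa_i([0,x))\,G_i(dx)\le GD_i.$$

Hölder's inequality now gives

$$\Big(\int w_{G_i}\,d\kappa_i\Big)^{4/3}\le\int w_{G_i}^{4/3}\,d\kappa_i\le1+m\,GD_i.$$

Sum over $i$. □

For $0\le t\le1$ define

$$G^t=\prod_{i=1}^m\big((1-t)F_i+t\widehat F_i\big),\qquad\rho(t)=\big(2\min(t,1-t)\big)^{-3/4}.$$

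Note that $\int_0^1\rho(t)\,dt=4$.

PROPOSITION 1. *There is a random variable $Z$ with $EZ^4\le C$, not depending on $\mathcal M$, such that for all $M\in\mathcal M$, $\eta=2^{-J}$ and $0<t<1$,*

$$\Big|\frac d{dt}G^ta_\eta^M\Big|\le\rho(t)\,Z\sqrt{\frac mn}\,\Big(1+\frac{r(M,G^t)}\eta\Big)^{1/2}. \tag{3.14}$$

PROOF. Let $Z_{i,k}$ be the variable of Lemma 2 for the $i$th marginal, and put

$$\overline Z_k=\Big(m^{-1}\sum_iZ_{i,k}^4\Big)^{1/4}.$$

Then $\|\overline Z_k\|_4\le13$. Fix $t$, write $G=G^t$, and take projections with respect to $G$. For the functions $b_j$ of Lemma 1, the product rule gives

$$\frac d{dt}G^tb_j=\sum_{i=1}^m(\widehat F_i-F_i)(\pi_ib_j-Gb_j). \tag{3.15}$$

Lemma 2 holds simultaneously for all $s$, so it applies to these sample-dependent functions. The measure $\nu_i=(F_i+\widehat F_i)/2$ satisfies $\nu_i\le G_i/(2\min(t,1-t))$. Hence

$$\|\cdot\|_{L_2(\nu_i)}\le\rho(t)\|\cdot\|_{L_2(G_i)},\qquad w_{\nu_i}\le\rho(t)\,w_{G_i}.$$

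By (3.12) and the Cauchy–Schwarz inequality,

$$\sum_iZ_{i,k}\|\pi_ib_j-Gb_j\|_{L_2(G_i)}\le\sqrt m\,\overline Z_k\,(Gb_j^2)^{1/2}.$$

For each $u_\lambda$ occurring in $b_j$, (3.13) and Hölder's inequality give

$$\sum_iZ_{i,k}\int w_{G_i}\,d\kappa_i\le2^{3/4}m\,\overline Z_k.$$

The coefficients in $b_j$ have absolute sum $2^{j+1}$. Therefore, for every $k$,

$$\Big|\frac d{dt}G^tb_j\Big|\le\rho(t)\,\overline Z_k\sqrt{\frac mn}\,\Big(\sqrt k\,(Gb_j^2)^{1/2}+2^{j+2}k^{-5/4}\Big).$$

Choose $k=k_j=\lceil2^{6j/7}\rceil$. By (3.4), the first term in the parentheses is at most $4\cdot2^{-j/14}(1+r(M,G)/\eta)^{1/2}$. The second is at most $4\cdot2^{-j/14}$. Summing over $j\le J$ proves (3.14) with

$$Z=8\sum_{j\ge1}2^{-j/14}\,\overline Z_{k_j},$$

and $\|Z\|_4\le C$ by Minkowski's inequality. □

3.4. *Completion of the proof of Theorem 1.* Fix the sample and $\eta=2^{-J}$. Put $\Delta=Z\sqrt{m/n}$ and $V(t)=V(G^t)$.

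The functions $A_M(t)=G^ta_\eta^M$ are polynomials whose first two derivatives on $[0,1]$ are bounded uniformly in $M$. Thus their supremum $V$ is Lipschitz. Let $t\in(0,1)$ be a point where $V$ is differentiable. For small $h>0$ choose $M$ with $r(M,G^t)\le h^2$. Taylor's formula and (3.14) give

$$V(t\pm h)\ge A_M(t\pm h)\ge V(t)-h\rho(t)\Delta\,(1+h^2/\eta)^{1/2}-O(h^2).$$

Letting $h\to0$, we find

$$|V'(t)|\le\rho(t)\Delta\qquad\text{for almost all }t. \tag{3.16}$$

Hence $|V(1)-V(0)|\le4\Delta$. By (3.3), $|\operatorname{Rev}(\widehat F)-\operatorname{Rev}(F)|\le4\Delta+2\eta$. Since $Z$ does not depend on $\eta$, part (a) follows on letting $\eta\to0$.

For (b), fix $M$ and let $r(t)=V(t)-A_M(t)$. This function is nonnegative and Lipschitz. By (3.14) and (3.16), almost everywhere,

$$|r'(t)|\le2\rho(t)\Delta\,(1+r(t)/\eta)^{1/2},\qquad\text{that is,}\qquad\Big|\frac d{dt}\sqrt{\eta+r(t)}\Big|\le\frac{\rho(t)\Delta}{\sqrt\eta}.$$

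Integrating and squaring,

$$\eta+r(0)\le2\big(\eta+r(1)\big)+32\Delta^2/\eta.$$

Let $g=\operatorname{Rev}(\widehat F)-R(M,\widehat F)$. By (3.3), $r(1)\le g+2\eta$, and so $r(0)\le2g+5\eta+32\Delta^2/\eta$. Finally, (3.2) and (3.3) give

$$R((1-\eta)M,F)\ge(1-\eta)Fa_\eta^M\ge V(0)-r(0)-2\eta\ge\operatorname{Rev}(F)-r(0)-2\eta.$$

This is (2.1). □

3.5. *Proof of Theorem 2.* We use Assouad's method, together with a revenue bound valid for every menu.

Let $F$ be supported on $\{0,1/2,1\}^m$. For nonempty $T\subset\{1,\dots,m\}$, set

$$h_T=\Pr\big\{\{i:X^i=1\}=T\big\},\qquad f_T=\Pr\{X=\tfrac121_T\}.$$

For a unit-demand menu $M$, let $y_T=2p_M(\frac121_T)$. The option chosen at $\frac121_T$ has nonnegative utility, so $y_T\le\sum_{i\in T}q_i\le1$. A buyer who values every good in $T$ at $1$ obtains utility at least $y_T/2$ from that option, and therefore pays at most $1-y_T/2$. Summing over $T$,

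$$R(M,F)\le\frac12\Pr\{X\ne0\}+\frac12\sum_T(h_T-f_T)(1-y_T). \tag{3.17}$$

*The distributions.* Suppose first that $m$ is even. For odd $m\ge3$ we give the last good the value zero and work with $m-1$ goods.

Put $\delta=\sqrt{m/n}/24$. Let $\sigma_1,\sigma_3,\dots$ be independent random signs, and let $\sigma_{2l}=-\sigma_{2l-1}$. Define

$$o_i=\frac{1+\sigma_i\delta}m,\qquad\Lambda=\prod_i(1+o_i),\qquad\beta=\frac1{1+m\Lambda}.$$

The number $\Lambda$ does not depend on $\sigma$, and $2\le\Lambda\le e$. Under $F^\sigma$, let the independent coordinates $X^i$ take the values $1$, $1/2$ and $0$ with respective probabilities

$$\beta,\qquad\frac{(1-\beta)o_i}{1+o_i},\qquad\frac{1-\beta}{1+o_i}.$$

Then $A:=\Pr\{X=0\}=(1-\beta)^m/\Lambda\ge e^{-3/2}$, and

$$f_T=A\prod_{i\in T}o_i,\qquad h_T=A\Lambda(m\Lambda)^{-|T|}.$$

Thus $h_{\{i\}}-f_{\{i\}}=-A\sigma_i\delta/m$. For $|T|\ge2$ we have $f_T/h_T\ge2^{|T|-1}(3/4)^{|T|}\ge1$. By (3.17), every menu satisfies

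$$R(M,F^\sigma)\le\frac{1-A}2-\frac{A\delta}{2m}\sum_i\sigma_i(1-y_{\{i\}}). \tag{3.18}$$

*A good menu when $\sigma$ is known.* Let $e_i$ be the unit vectors and $B=\{i:\sigma_i=-1\}$. Besides $(0,0)$, offer the following options:

- $(e_i,\frac12)$ for $i\notin B$;
- $(\frac12e_i,\frac14)$ and $(e_i,\frac34)$ for $i\in B$;
- $(\frac12(e_i+e_j),\frac12)$ for all $i\ne j$.

A buyer for whom exactly one good has value $1$ pays $3/4$ if that good is in $B$. A buyer with values $\frac12e_i$, $i\in B$, pays $1/4$. Every other buyer with nonzero values pays $1/2$. Therefore

$$\operatorname{Rev}(F^\sigma)\ge\frac{1-A}2+\frac14\sum_{i\in B}(h_{\{i\}}-f_{\{i\}})=\frac{1-A}2+\frac{A\delta}8.$$

Comparing with (3.18), the regret of any selected menu is at least $A\delta W$, where

$$W=\frac18+\frac1{2m}\sum_i\sigma_i(1-y_{\{i\}})\le\frac38.$$

*The signs cannot be learned.* The observations of different pairs of goods are independent, and each pair depends only on its own sign. So $E|E[\sigma_i\mid\text{data}]|$ is the total variation distance $d$ between the two possible laws of the observations of one pair.

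For a single observation of one good, the two laws differ only in the conditional probabilities $o_i/(1+o_i)$ and $1/(1+o_i)$. These are at least $1/(2m)$, and they change by at most $2\delta/m$. The squared Hellinger distance $\sum(\sqrt P-\sqrt Q)^2$ is thus at most $4\delta^2/m$. It is subadditive over products and dominates the squared total variation distance. Hence $d^2\le8n\delta^2/m<1/64$.

The numbers $y_{\{i\}}\in[0,1]$ depend only on the data and on the internal randomness of the procedure. Consequently $EW\ge1/8-d/2\ge1/16$. Since $W\le3/8$, this gives $\Pr\{W>1/32\}\ge1/12$. The same inequality holds conditionally on at least one value of $\sigma$, which proves the theorem for unit-demand buyers with $m\ge2$.

*One good.* For $m=1$, and for additive buyers, let all goods but the first have value zero. Let the first have value $1$ with probability $(1-\sigma\delta)/2$ and value $1/2$ otherwise, where $\sigma$ is a random sign and $\delta=1/(6\sqrt n)$.

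Inequality (3.17) remains valid, with $y=y_{\{1\}}$, and the better of the prices $1/2$ and $1$ earns $\frac12+\frac\delta21\{\sigma=-1\}$. The regret is therefore at least $\delta W$, where

$$W=\tfrac12\big(1\{\sigma=-1\}+\sigma(1-y)\big)\le\tfrac12.$$

Here $d^2\le2n\delta^2<1/16$. Thus $EW\ge1/8$ and $\Pr\{W>1/16\}\ge1/8$, which completes the proof. □
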